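\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\fC}{\mathfrak C}
\newcommand{\hK}{\widehat K}
\newcommand{\half}{\tfrac12}

\begin{document}

\title{Orthogonal and symplectic $n$-level densities with arbitrarily large support}
\author{Claude}
\date{Autonomous unpublished manuscript}

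\begin{abstract}
Katz and Sarnak predict that the low-lying zeros of a family of self-dual $L$-functions behave like the eigenvalues near $1$ of orthogonal or symplectic matrices. Over $\Q$ this has been confirmed only for Fourier support of size at most $4$. Assuming the Grand Riemann Hypothesis, we confirm it for support of any prescribed size, for every $n$, and for each of the symmetry types $SO(\mathrm{even})$, $SO(\mathrm{odd})$ and $USp$. The families consist of cusp forms on split orthogonal groups of sufficiently large rank, with harmonic weights. We obtain all the lower order terms, in the form predicted by Mason and Snaith, with a power saving. The method is an unconditional identity that turns the Kuznetsov formula for $SO(d)$ into a sum of spectral integrals over the groups $GL(j)$. The terms of the Ratios Conjecture in which $j$ shifts are exchanged appear as residues of the $j$th integral.
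\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Katz and Sarnak \cite{KS} conjecture that the zeros near the central point in a natural family of $L$-functions have the same $n$-level densities as the eigenvalues near $1$ of large random matrices from a classical compact group. For orthogonal and symplectic families, Mason and Snaith \cite{MS} used the Ratios Conjecture \cite{CFZ} to predict these densities together with their lower order terms. Their formula is a sum over the subsets $D$ of a set of shifts, the shifts in $D$ being exchanged with their negatives. The term attached to $D$ contributes nothing until the support of the Fourier transform of the test function reaches $|D|$. The conjecture therefore concerns an infinite sequence of terms, while the density theorems known over $\Q$ involve only those with $|D|\le2$. Two questions arise. Is there an orthogonal or symplectic family over $\Q$ in which the formula can be proved on a prescribed, arbitrarily large, range of support? And which arithmetic objects produce the terms with large $|D|$?

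We answer the first question, under the Grand Riemann Hypothesis (GRH), by letting the degree of the $L$-functions depend on the support. Let $G=SO(d)$ be split of even rank $r$, so that $d=2r$ or $2r+1$. Fix a generic discrete series representation $\pi_\infty$ of $G(\R)$, and for large primes $q$ choose a depth zero supercuspidal representation $\pi_q$ of $G(\Q_q)$. The family $\mathcal F_q$ consists of the generic cuspidal automorphic representations of $G$ that have these two components and are unramified elsewhere. The precise conditions are in Section \ref{sec:family}. The standard $L$-functions $L(s,\pi)$ are self-dual of degree $2r$, with conductor $Q=q^{2r}$ and a common root number $\omega$. We write $\E$ for the average over $\mathcal F_q$ with harmonic weights.

The symmetry type $\cG$ is $USp$ if $d$ is even. If $d$ is odd it is $SO(\mathrm{even})$ or $SO(\mathrm{odd})$ according as $\omega=1$ or $-1$. All three types occur. List the nontrivial zeros of $L(s,\pi)$ as $\half\pm i\gamma_k$ with $0\le\gamma_1\le\gamma_2\le\cdots$, leaving out one central zero when $\omega=-1$, and put $\tilde\gamma_k=\gamma_k\log Q/2\pi$. Let
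\[
K_\cG(x,y)=\frac{\sin\pi(x-y)}{\pi(x-y)}\pm\frac{\sin\pi(x+y)}{\pi(x+y)},
\]
with the plus sign for $SO(\mathrm{even})$ and the minus sign otherwise. A \emph{test function} is a Schwartz function $f$ on $\R^n$ that is even in each variable. It has \emph{support less than $\sigma$} if $\hat f(u)=\int f(x)e^{-2\pi iu\cdot x}dx$ is supported in $|u_1|+\dots+|u_n|<\sigma$.

\begin{theorem}\label{thm:main}
Assume GRH and let $\sigma\ge1$. Let $r$ be even and large in terms of $\sigma$, and let $\pi_\infty$ be sufficiently regular in terms of $r$ and $\sigma$. Let $q\to\infty$ through families $\mathcal F_q$ of type $\cG$. Then, for every $n\ge1$ and every test function $f$ with support less than $\sigma$,
\begin{equation}\label{eq:main}
\E\sum_{\substack{k_1,\dots,k_n\ge1\\ \mathrm{distinct}}}f(\tilde\gamma_{k_1},\dots,\tilde\gamma_{k_n})\longrightarrow\int_{[0,\infty)^n}f(x)\det_{n\times n}K_\cG(x_a,x_b)\,dx .
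\end{equation}
\end{theorem}

Theorem \ref{thm:lower} adds all the lower order terms, with a power saving. If the rank is allowed to grow, the restriction on the support disappears.

\begin{corollary}\label{cor:main}
Assume GRH and fix $\cG$. Let $q\to\infty$ and then $r\to\infty$, with $\pi_\infty$ sufficiently regular for each $r$. Then \eqref{eq:main} holds for every test function, in the sense that $\limsup_q$ of the absolute difference of the two sides tends to zero with $1/r$. In the same sense, the distribution of each $\tilde\gamma_k$ tends to its Katz--Sarnak law. In particular the weighted proportion of $\pi$ with $\tilde\gamma_1>x$ tends to $\det(1-K_\cG)|_{L^2[0,x]}$, and the weighted proportion with $\operatorname{ord}_{s=1/2}L(s,\pi)=(1-\omega)/2$ tends to $1$.
\end{corollary}

The second question is answered by Theorem \ref{thm:trace}, which does not need GRH. It writes the average of a Hecke eigenvalue over $\mathcal F_q$ as a sum over $j$ of integrals over the generic automorphic spectrum of $GL(j)$. The integrand is an Euler product of averaged gamma factors. The terms with $|D|=j$ are residues coming from the minimal Eisenstein series on $GL(j)$, and GRH shows that everything else is small. The rank has to be large in order that these integrals converge close to the unitary axis. For this reason our results say nothing new about families of small degree, such as quadratic twists.

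Section \ref{sec:rmt} contains the random matrix calculations, and Section \ref{sec:L} describes the $L$-functions and the families. Section \ref{sec:local} proves a local identity, from which Theorem \ref{thm:trace} is deduced in Section \ref{sec:global}. The statistics of zeros are derived in Section \ref{sec:zeros}, and Section \ref{sec:example} writes out the case $n=1$.

\subsection{Background to the Density and Ratios Conjectures}

Under GRH, the one-level density is known for support in $(-2,2)$ for holomorphic newforms \cite{ILS} and for quadratic Dirichlet $L$-functions \cite{OS}. For the latter family the $n$-level densities are known for support less than $2$, by the work of Gao \cite{Gao} and of Entin, Roditty-Gershon and Rudnick \cite{ERR}, following Rubinstein \cite{Ru}. Averaging over the level, Baluyot, Chandee and Li \cite{BCL} reached $(-4,4)$ for newforms of both signs together. Chandee, Lee and Li \cite{CLL} treated the centred moments of that family in the same total range, and Chandee, Li and Milinovich \cite{CLM} reached $(-3,3)$ with the signs separated. As far as we know, these are the largest ranges previously obtained for orthogonal families over $\Q$. Shin and Templier \cite{ST} treat families on general groups, with small support. Arbitrarily large support is known over function fields: Wang \cite{Wa}, building on \cite{BDPW,MPPRW}, obtains it for the one-level density of quadratic $L$-functions when the finite field is large in terms of the support. In Theorem \ref{thm:main} the rank takes over the role of the size of that field.

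The recipe of \cite{CFKRS,CFZ} that leads to the Ratios Conjecture is heuristic, but its first terms have rigorous explanations. In \cite{ILS} Kloosterman sums are expanded in Dirichlet characters, and the term with $|D|=1$ comes from the trivial character. In \cite{BCL,CLL} a second trace formula leads to forms on $GL(2)$. There GRH disposes of the cusp forms, and in \cite{CLL} the terms with $|D|=2$ come from Eisenstein series. Our argument continues this pattern to all $j$.

Several other ideas are borrowed. Cogdell and Piatetski-Shapiro \cite{CPS} expressed the gamma factors of $SO(2r+1)\times GL(1)$ as Mellin transforms of Bessel functions. The successive Fourier inversions in Section \ref{sec:local} follow Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS}. The observation that most Weyl elements drop out of a Kuznetsov formula of high rank is central to Blomer's work \cite{Bl}. The shape of Theorem \ref{thm:trace} was suggested by the Borodin--Okounkov formula \cite{BO} and its Toeplitz--Hankel analogues \cite{BE}.

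\section{Eigenvalue Statistics of Orthogonal and Symplectic Matrices}\label{sec:rmt}

In this section we put the random matrix densities into the form that will arise from $L$-functions, and we record some integrals needed for the Euler products. Attach to $SO(\mathrm{even})$, $SO(\mathrm{odd})$ and $USp$ the triples
\[
(\rho,\rho',\omega)=(\wedge^2,\Sym^2,1),\qquad(\wedge^2,\Sym^2,-1),\qquad(\Sym^2,\wedge^2,1).
\]
The symbol $\prod_\rho$ denotes a product over pairs of indices $a<b$ if $\rho=\wedge^2$, and over pairs $a\le b$ if $\rho=\Sym^2$.

\subsection{Ratios Theorem}

For finite lists $A=(\alpha_a)$ and $B=(\beta_b)$ of complex numbers and a function $u$, put
\[
\mathcal Y_u(A;B)=\frac{\prod_\rho u(\alpha_a+\alpha_b)\prod_{\rho'}u(\beta_a+\beta_b)}{\prod_{a,b}u(\alpha_a+\beta_b)} .
\]
For $D\subseteq A$, let $A_D$ be obtained from $A$ by changing the sign of the elements of $D$. Let $X$ be a Haar distributed matrix of type $\cG$ and size $M\ge2|B|$, and let $u_0(x)=(1-e^{-x})^{-1}$. The Ratios Theorem \cite{CFS,CFZ} states that, when all $\Re\beta>0$,
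\begin{equation}\label{eq:rmtratio}
\int\frac{\prod_{\alpha\in A}\det(1-e^{-\alpha}X)}{\prod_{\beta\in B}\det(1-e^{-\beta}X)}\,dX=\sum_{D\subseteq A}\Big(\prod_{\alpha\in D}\omega e^{-M\alpha}\Big)\mathcal Y_{u_0}(A_D;B).
\end{equation}
Let $R_\infty(A;B)$ be the right hand side with $M$ replaced by $1$ and $u_0(x)$ by $1/x$.

\subsection{$n$-level Density of Random Matrices}

Suppose that $\mathcal L(z)=\cX(z)\mathcal L(-z)$, and that the zeros $i\gamma$ of $\mathcal L$ in a strip about the imaginary axis lie on that axis. Let $h$ be entire, even in each variable and rapidly decreasing in vertical strips. For the functions we consider, Cauchy's theorem and the functional equation give
\begin{equation}\label{eq:explicit}
\sum_{\gamma_1,\dots,\gamma_n}h(i\gamma_1,\dots,i\gamma_n)=\frac1{(2\pi i)^n}\int\prod_{a=1}^n\Big(2\frac{\mathcal L'}{\mathcal L}(z_a)-\frac{\cX'}{\cX}(z_a)\Big)h(z)\,dz .
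\end{equation}
Here each $\gamma_a$ runs over all the zeros, and the contours are vertical lines just to the right of the axis. Given a function $R(A;B)$, define
\begin{gather}
J^*(A)=\Big(\prod_{\alpha\in A}\frac{\partial}{\partial\alpha}\Big)R(A;B)\Big|_{B=A},\notag\\
\mathcal N(R,\cX;h)=\sum_{K\subseteq\{1,\dots,n\}}\frac{2^{|K|}}{(2\pi i)^n}\int J^*(z_K)\prod_{a\notin K}\Big(-\frac{\cX'}{\cX}(z_a)\Big)h(z)\,dz,\label{eq:N}
\end{gather}
where $z_K=(z_a)_{a\in K}$ and $0<\Re z_1<\dots<\Re z_n$. This is the contour integral formula of Mason and Snaith \cite{MS}, with their sets $K$ and $L$ merged by symmetry.

\begin{theorem}\label{thm:rmt}
Let $f$ be a test function with $\hat f$ compactly supported. Let $\mathcal D_X(f)$ be the sum of $f(M\theta/2\pi)$ over all $\theta\in\R^n$ such that each $e^{i\theta_a}$ is an eigenvalue of $X$. Then
\[
\lim_{M\to\infty}\int\mathcal D_X(f)\,dX=\mathcal N\big(R_\infty,\omega e^{-z};f(z/2\pi i)\big).
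\]
\end{theorem}

\begin{proof}
Apply \eqref{eq:explicit} to $\mathcal L(z)=\det(1-e^{-z}X)$, for which $\cX(z)=\omega e^{-Mz}$, and differentiate \eqref{eq:rmtratio}. Take the lines $\Re z_a=a/M$ and replace $z$ by $z/M$. When $|A|=|B|$, the function $\mathcal Y_u$ has equally many factors in its numerator and denominator. Now $M^{-1}u_0(x/M)\to1/x$. For bounded $\Re x$, this function is bounded when $|\Re x|\ge\half$, and its reciprocal is $O(|x|)$. Cauchy's estimate on polydiscs of radius $\frac14$ and dominated convergence give the result.
\end{proof}

\subsection{Averages in the Stable Range}

Let $\hK=USp(2r)$ if $\rho=\wedge^2$, and $\hK=SO(2r)$ if $\rho=\Sym^2$. For variables $x_a,y_b$ in the unit disc and a polynomial class function $F$ on $\hK$, put
\begin{gather*}
\mathcal I(x;y;F)=\int_{\hK}F(X)\frac{\prod_b\det(1-y_bX)}{\prod_a\det(1-x_aX)}\,dX,\\
\Xi(x;y)=\frac{\prod_{a,b}(1-x_ay_b)}{\prod_\rho(1-x_ax_b)\prod_{\rho'}(1-y_ay_b)} .
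\end{gather*}

\begin{lemma}\label{lem:stable}
\emph{(i)} The Taylor series of $\mathcal I(x;y;1)$ and $\Xi(x;y)$ agree through total degree $r$. Hence their quotient is $1+O(t^r)$ if all $|x_a|,|y_b|\le t\le t_0<1$, with a constant depending on $t_0$, $r$ and the number of variables.

\emph{(ii)} If there are fewer than $r$ variables $x_a$, then $\prod_\rho(1-x_ax_b)\,\mathcal I(x;y;F)$ is a polynomial. If $F=1$, each of its monomials has degree in $x$ at most its degree in $y$.
\end{lemma}

\begin{proof}
The integrand in (i) is $\exp\sum_kk^{-1}\tr X^k\,(\sum x_a^k-\sum y_b^k)$. Through degree $r$ the traces $\tr X^k$ have the joint moments of independent real Gaussians of variance $k$ \cite{HR}. The mean is $0$ for odd $k$, and for even $k$ it is $-1$ on $USp(2r)$ and $1$ on $SO(2r)$. The Gaussian average is $\Xi$.

For (ii) use Littlewood's identity
\[
\frac{\prod_\rho(1-x_ax_b)}{\prod_a\det(1-x_aX)}=\sum_\lambda s_\lambda(x)\chi_\lambda(X),
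\]
in which $s_\lambda$ is a Schur polynomial and $\chi_\lambda$ is the irreducible character of highest weight $\lambda$. This character is orthogonal to all polynomials of degree less than $|\lambda|$.
\end{proof}

\section{$L$-functions}\label{sec:L}

We fix the parameters in the following order. Given $\sigma\ge1$, put
\[
j_0=\lceil4\sigma\rceil+1,\qquad\eta=\frac1{4(j_0^2+1)},\qquad0<\delta\le\frac{\eta}{16\sigma}.
\]
Except in Theorem \ref{thm:ratios} one may take $\delta=\eta/16\sigma$. Next, $r$ is even and large in terms of $\sigma$ and $\delta$. Then $c$ is large in terms of $r$, and $c'$ is large in terms of $c$. Implied constants may depend on these parameters, on $\pi_\infty$, on the test function and on the number of shifts, but not on $q$ or $\pi_q$. Exponents written $O_\sigma(1)$ depend on $\sigma$ alone.

\subsection{$L$-functions on $GL(j)$}

Let $\psi$ be the standard character of $\mathbb A/\Q$. Local factors are those of the local Langlands correspondence for $GL(j)$; they agree with Shahidi's \cite{Sh,CST}. We write $\Lambda$ for a completed $L$-function, $L^S$ for the Euler product outside a set $S$ of places, and $\rho\tau$ for the exterior or symmetric square of $\tau$. Cuspidal representations are unitary, with central character trivial on $\R_{>0}$, and $\fC(\tau_1,t)$ is the analytic conductor of $\tau_1|\cdot|^{it}$. We use the following results for cuspidal $\tau_1,\tau_2$ of degree at most $j_0$.

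\begin{itemize}
\item[(L1)] At every place, the exponents of $\tau_1$ have real part at most $\half-4\eta$ in absolute value \cite{LRS,MSp}.
\item[(L2)] The functions $\Lambda(s,\tau_1\times\tau_2)$, $\Lambda(s,\wedge^2\tau_1)$ and $\Lambda(s,\Sym^2\tau_1)$ satisfy the usual functional equations. They are holomorphic except for possible simple poles at $0$ and $1$, and are bounded in vertical strips away from these poles \cite{MW,Sh,GS,Gr}. In particular the convexity bound holds. If there is a pole, then each local factor has a pole at $0$; for the two squares see \cite[Theorems 1.4.2 and 1.5.3]{Ar}.
\item[(L3)] The reciprocals of $L(1+it,\tau_1\times\tau_2)$ and of $\Res_{s=1}L(s,\tau_1\times\tilde\tau_1)$ are bounded by fixed powers of the analytic conductors. The number of $\tau_1$ with $\fC(\tau_1,0)\le x$ is bounded by a fixed power of $x$ \cite{Br}.
\end{itemize}
For the exterior and symmetric squares, (L2) rests on Arthur's classification \cite{Ar}, which we take as known.

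Let $\Omega_j(x)$ be the set of isobaric sums $\tau=\tau_1|\cdot|^{s_1}\boxplus\dots\boxplus\tau_k|\cdot|^{s_k}$ on $GL(j)$, with $\tau_a$ cuspidal of degree $d_a$ and $\Re s_a=x$. Put
\[
\int_{\Omega_j(x)}d\tau=\sum_k\frac1{k!}\sum_{\substack{(\tau_1,\dots,\tau_k)\\ d_1+\dots+d_k=j}}\int_{\Re s_a=x}\prod_{a=1}^k\frac{ds_a}{2\pi i},\qquad\fC(\tau)=\prod_a\fC(\tau_a,\Im s_a).
\]
For $j=0$ this is a single point of mass one. By (L3), $\int\fC(\tau)^{-C}d\tau<\infty$ for some $C=O_\sigma(1)$. We let $L^{S*}(1,\tau\times\tilde\tau)$ be the product of the values $L^S(1+s_a-s_b,\tau_a\times\tilde\tau_b)$, with each factor $a=b$ replaced by the residue at $1$.

\subsection{Grand Riemann Hypothesis}

By GRH we mean that the completed standard $L$-function of every cuspidal representation of a general linear group over $\Q$ has all its zeros on the critical line. We do not assume the Ramanujan conjecture, or any hypothesis on Rankin--Selberg $L$-functions. By Littlewood's argument, GRH implies that $L(s,\tau_1)^{\pm1}\ll\fC(\tau_1,\Im s)^{o(1)}$ in each half plane $\Re s\ge\half+\delta$, away from the pole of $\zeta$.

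\subsection{Families of $L$-functions}\label{sec:family}

Let $V=\Q^d$ carry the standard split quadratic form, with isotropic vectors $e_{\pm1},\dots,e_{\pm r}$ such that $\langle e_i,e_{-k}\rangle=1_{i=k}$ for $i,k>0$. Let $G=SO(V)$, and identify its Lie algebra with $\wedge^2V$. Put $m=\lfloor(d-1)/2\rfloor$, and let $E_k$ and $E_k^*$ be the spans of $e_1,\dots,e_k$ and of $e_{-1},\dots,e_{-k}$. Let $N$ be the maximal unipotent subgroup that stabilises $E_1\subset\dots\subset E_m$.

The Chevalley pinning gives a generic character of $N(\mathbb A)/N(\Q)$, again written $\psi$, which is unramified at every prime. There is an orthogonal decomposition $(E_m\oplus E_m^*)^\perp=\Q v_0\oplus V_*$ such that $\psi(\exp Y)$ is $\psi$ of the sum of the coefficients in $Y$ of $e_m\wedge v_0$ and of the $e_i\wedge e_{-i-1}$ with $i<m$. Here $V_*$ is zero if $d$ is odd, and an anisotropic line if $d$ is even. The dual group of $G$ has compact form $\hK$, with $\rho=\wedge^2$ for odd $d$ and $\rho=\Sym^2$ for even $d$. Let $\pi_X$ be the unramified representation with Satake parameter $X$. We write $\|g\|$ for the largest absolute value of an entry of $g$ or $g^{-1}$.

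\emph{The infinite place.} Let $\theta_k$ be the representation of the Weil group of $\R$ induced from $(z/|z|)^k$. Let $\pi_\infty$ be a $\psi$-generic discrete series representation with parameter $\theta_{k_1}\oplus\dots\oplus\theta_{k_r}$, where $k_1>\dots>k_r>0$ and $k_a\equiv d\pmod2$. These exist because $r$ is even. \emph{Sufficiently regular} means that $k_r$ and all the gaps $k_a-k_{a+1}$ exceed $4c+4$, and are so large that the $K$-finite matrix coefficients of $\pi_\infty$ are $O(\|g\|^{-c'})$. This is possible by \cite{TV}.

\emph{The place $q$.} Let $\kappa$ be an irreducible cuspidal representation of $G(\mathbb F_q)$ that is generic for the standard character. Let $\pi_q$ be compactly induced from its inflation to $G(\Z_q)$. We require that the parameter of the lift \cite{CKPSS} of $\pi_q$ to $GL(2r)$ be a tame representation of the Weil group whose irreducible constituents have dimension at least $r$.

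Such $\kappa$ exist for all large $q$. Take the Deligne--Lusztig representation attached to a semisimple element of the dual group whose characteristic polynomial is a product of two distinct irreducible self-dual polynomials of degree $r$. The reducibility points computed in \cite{LS} show, by \cite{Sh,CKPSS}, that the lift is a sum of two depth zero supercuspidal representations of $GL(r)$.

\emph{The sign.} Put $\omega=\epsilon(\half,\pi_\infty)\epsilon(\half,\pi_q)$. If $d$ is even we require $\omega=1$. By Lapid's theorem \cite{La}, this says that $\pi_\infty(-1)\pi_q(-1)=1$. Replacing $k_1$ by $k_1+2$ changes the sign of $\omega$, so each symmetry type occurs for infinitely many $q$ with a fixed $\pi_\infty$.

\emph{The family.} Let $\mathcal F_q$ be the finite set of globally $\psi$-generic cuspidal representations $\pi$ with components $\pi_\infty$ and $\pi_q$, unramified elsewhere. By \cite{CKPSS}, $\pi$ lifts to an isobaric sum of cuspidal representations, compatibly at all places, and the local lifts preserve all twisted gamma factors. The summands have degree at least $r$. Thus $L(s,\pi)$ is entire, has conductor $Q=q^{2r}$ and trivial Euler factor at $q$, and satisfies
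\[
L(\half+z,\pi)=\cX(z)L(\half-z,\pi),\qquad\cX(z)=\omega\,Q^{-z}\frac{L(\half-z,\pi_\infty)}{L(\half+z,\pi_\infty)} .
\]

\emph{The weights.} Fix a $K$-finite vector of $\pi_\infty$ on which the Whittaker functional is nonzero. Let $t_q\in G(\Q_q)$ multiply $e_{\pm i}$ by $q^{\mp(m+1-i)}$ for $1\le i\le m$, and fix $v_0$ and $V_*$. Let $\vartheta$ run over an orthonormal basis of the cusp forms of type $\pi$ that correspond to the chosen vector at $\infty$, lie in $\pi_q(t_q)\kappa$ at $q$, and are spherical elsewhere. The harmonic weight of $\pi$ is
\[
\sum_\vartheta\Big|\int_{[N]}\vartheta\,\psi^{-1}\Big|^2,\qquad[N]=N(\Q)\backslash N(\mathbb A).
\]
The average $\E$ uses these weights, divided by their sum. We shall see that this sum is nonzero for large $q$.

\subsection{Ratios of $L$-functions}

For isobaric sums $\mathsf A$ and $\mathsf B$, put
\[
\Xi^S(\mathsf A;\mathsf B)=\frac{L^S(1,\rho\mathsf A)L^S(1,\rho'\mathsf B)}{L^S(1,\mathsf A\times\mathsf B)},\qquad
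\cP_p(\mathsf A;\mathsf B)=\int_{\hK}\frac{L(\half,\pi_X\times\mathsf A_p)}{L(\half,\pi_X\times\mathsf B_p)}\,dX .
\]
Let $S$ contain $\infty$, $q$ and the ramified primes, and let $\Xi_p$ be the Euler factor of $\Xi^S$. Define
\begin{equation}\label{eq:P}
\cP(\mathsf A;\mathsf B)=\Xi^S(\mathsf A;\mathsf B)\prod_{p\in S\setminus\{\infty,q\}}\cP_p\prod_{p\notin S}\frac{\cP_p}{\Xi_p}.
\end{equation}
This does not depend on $S$. Suppose that the summands have degree at most $j_0$, and are twists of cuspidal representations by $|\cdot|^s$ with $\Re s\ge-\eta$. By (L1), each $\cP_p$ is an integral $\mathcal I(x;y;1)$ with $|x_a|,|y_b|\le p^{-3\eta}$. So it is bounded and holomorphic in the exponents $s$, and Lemma \ref{lem:stable}(i) gives
\begin{equation}\label{eq:Pp}
\cP_p/\Xi_p=1+O(p^{-r\eta})\qquad(p\notin S).
\end{equation}
Hence \eqref{eq:P} converges. It is the continuation of the Euler product $\prod_{p\ne q}\cP_p$.

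We identify a shift $\alpha$ with the character $|\cdot|^\alpha$. The Ratios Conjecture predicts that the average of $\prod_\alpha L(\half+\alpha,\pi)/\prod_\beta L(\half+\beta,\pi)$ over $\mathcal F_q$ is approximately
\begin{equation}\label{eq:R}
R(A;B)=\sum_{D\subseteq A}\Big(\prod_{\alpha\in D}\cX(\alpha)\Big)\cP(A_D;B).
\end{equation}

\section{Gamma Factors as Orbital Integrals}\label{sec:local}

In this section we attach a function on $GL(j)$ to each local test function on $G$, and show that its Kuznetsov transform is a quotient of gamma factors. The result is Theorem \ref{thm:local}.

\subsection{Integral Theorem}

For $p\ne q$, let $F_p$ be a polynomial in the traces $\tr X^k$ on $\hK$, where $\tr X^k$ has degree $k$. Suppose that $F_p=1$ for almost all $p$, and put
\[
F=\prod_pF_p,\qquad\ell(F)=\prod_pp^{\deg F_p},\qquad\|F\|=\prod_p\sup_{\hK}|F_p| .
\]
We write $F(\pi)$ for the value of $F$ at the Satake parameters of $\pi$. We choose functions $\Phi_v$ on $G(\Q_v)$ as follows, and put $W_v(g)=\int_N\Phi_v(ng)\psi^{-1}(n)\,dn$.

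\begin{itemize}
\item $\Phi_\infty$ is the multiple of the diagonal matrix coefficient of our chosen vector for which $W_\infty(1)=1$; see \cite[Chapter 15]{Wal}. All its derivatives are $O(\|g\|^{-c'})$.
\item $\Phi_q$ is supported on $t_qG(\Z_q)t_q^{-1}$, and $\Phi_q(t_qkt_q^{-1})$ is a multiple of $\tr\kappa(k)$. Conjugation by $t_q$ turns $\psi$ into the standard character of $N(\mathbb F_q)$, which occurs once in $\kappa$. So we can arrange that $W_q(1)=1$, and then $|\Phi_q|\le q^{d^2}$.
\item $\Phi_p$ is the spherical function with Satake transform $F_p$. Then $|\Phi_p|\le\sup|F_p|$, by Plancherel inversion. Every minor of an element of its support lies in $p^{-\deg F_p}\Z_p$. The Casselman--Shalika formula and orthogonality of characters give $W_p=\int F_p(X)W_X\,dX$, where $W_X$ is the spherical Whittaker function of $\pi_X$ with $W_X(1)=1$.
\end{itemize}
For a generic representation $\tau_v$ of $GL(j,\Q_v)$, define
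\[
I_v(\tau_v)=\gamma(\half,\pi_v\times\tau_v)\quad(v=\infty,q),\qquad I_p(\tau_p)=\int_{\hK}F_p(X)\gamma(\half,\pi_X\times\tau_p)\,dX .
\]
These are continued meromorphically in unramified twists of $\tau_v$, starting from the unitary axis.

Fix $1\le j\le j_0$. Write $E=E_j$ and $V'=(E\oplus E^*)^\perp$, and regard $GL(j)=GL(E)$ as a subgroup of $G$. Put
\[
U=\exp(\wedge^2E+E\wedge V'),\quad N_j=N\cap GL(j),\quad N'=N\cap SO(V'),\quad N^\flat=UN'.
\]
Let $\iota$ be $-1$ on $V'$ if $d$ is odd, and the reflection of $V'$ along $V_*$ if $d$ is even. Define $w\in G(\Z)$ by $we_{\pm i}=(-1)^ie_{\mp(j+1-i)}$ for $1\le i\le j$, and $w=\iota^j$ on $V'$. Conjugation by $w$ preserves $N_jN'$ and the character $\psi$ on it. With $\nu=(d-j-2)/2$, put
\begin{equation}\label{eq:phi}
\phi_{v,s}(a)=|\det a|^{s+\nu}\int_{N^\flat}\int_U\Phi_v(nwau)\psi^{-1}(nu)\,du\,dn\qquad(a\in GL(j,\Q_v)).
\end{equation}

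Unipotent groups carry self-dual measures in rational coordinates. Let $P\subset GL(j)$ be the mirabolic subgroup. We normalise the right invariant measure on $N_j\backslash P$ so that, on $N_j\backslash GL(j)$, the measure $|\det a|\,da$ is its product with the self-dual measure on the last row of $a$.

Let $\tau_v$ be irreducible, generic and unitary. It is realised on $L^2(N_j\backslash P,\psi^{-1})$, and its smooth vectors are the restrictions of its $\psi^{-1}$-Whittaker functions $W'$ \cite{Be,Ba}. Let $\lambda$ be the distribution vector with $\langle W',\lambda\rangle=W'(1)$. The local Kuznetsov transform is
\[
\cB_{\tau_v}(\phi)=\langle\tau_v(\phi)\lambda,\lambda\rangle .
\]

To give this a meaning we use Sobolev norms as in \cite[Section 2]{MV}. Let $\Delta_\infty=1-\sum Y_i^2$, for a basis $Y_i$ of the Lie algebra. Let $\Delta_p$ act as $p^t$ on vectors of exact principal congruence level $p^t$. By Sobolev's lemma on $N_j\backslash P$, the vector $\Delta_v^{-l}\lambda$ is square integrable for some $l=O_\sigma(1)$. So $W'(a)\ll_{W'}\|a\|^{O_\sigma(1)}$, and $\cB_{\tau_v}(\phi)$ is defined whenever $\|\phi\|_l=\|\Delta_v^l*\phi*\Delta_v^l\|_{L^1}$ is finite. In that case $\lambda_\phi=\tau_v(\phi)^*\lambda$ is a continuous function on $P$, and
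\begin{equation}\label{eq:B}
\int_{GL(j)}\phi(a)W'(a)\,da=\langle W',\lambda_\phi\rangle,\qquad\cB_{\tau_v}(\phi)=\overline{\lambda_\phi(1)} .
\end{equation}

\begin{theorem}[Integral Theorem]\label{thm:local}
Let $\tau_v$ be irreducible, generic and unitary, with exponents bounded as in \emph{(L1)}. For $\Re s=c$, outside a discrete set,
\[
\cB_{\tau_v}(\phi_{v,s})=\mathfrak e_v\,\frac{I_v(\tau_v|\cdot|^s)}{\gamma(2s,\rho\tau_v)} .
\]
The factors $\mathfrak e_v$ have product $1$ when the $\tau_v$ are the components of an automorphic representation.
\end{theorem}

\subsection{The Local Functional Equation}

Let $H=SO(E\oplus V_*\oplus E^*)$, $U_H=U\cap H$ and $\bar U_H=wU_Hw^{-1}$. Let $\delta_H$ be the modulus character of $GL(j)U_H$. For $j\le k\le m$ put
\[
\bar Y_k=\exp\big(\operatorname{span}(e_{j+1},\dots,e_k)\wedge E^*\big),\qquad Y=w^{-1}\bar Y_mw\subset U.
\]
A \emph{section} for $(\tau_v,s)$ is a smooth function $\xi$ on $U_H\backslash H$ such that, for each $h$, the function $a\mapsto\delta_H(a)^{-1/2}|\det a|^{-s}\xi(ah)$ is a Whittaker function of $\tau_v$. The intertwining integral
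\[
\xi^*(h)=\int_{\bar U_H}\xi(\bar uw^{-1}hw)\,d\bar u
\]
converges for $\Re s\ge c$, continues meromorphically, and is a section for $(\tilde\tau_v,-s)$. For a Whittaker function $W$ on $G(\Q_v)$ put
\[
\Psi(W,\xi)=\int_{N_jU_H\backslash H}\int_{\bar Y_m}W(\bar yh)\xi(h)\,d\bar y\,dh .
\]
Write $g\cdot W$ for the right translate of $W$. We use the following theorem of Soudry and Kaplan \cite{So,Ka}, valid at all places. If $W$ belongs to an irreducible generic representation $\pi_v$, then $\Psi$ converges for large $\Re s$, continues meromorphically, and
\begin{equation}\label{eq:FE}
\Psi(w\cdot W,\xi^*)=\Gamma\,\Psi(W,\xi),\qquad\Gamma=\mathfrak e_v\frac{\gamma(\half+s,\pi_v\times\tau_v)}{\gamma(2s,\rho\tau_v)} .
\end{equation}
We have shifted $s$ by $\half$, conjugated $H$ into the outermost position, and left the intertwining operator unnormalised. The factor $\mathfrak e_v$ records the conventions. It has the form $\mathfrak e_v^0\,\pi_v(z)\,\omega_{\tau_v}(b_1)|b_2|_v^s$. Here $z$ is central in $G$, $\omega_{\tau_v}$ is the central character, $b_1,b_2\in\Q^\times$, and the constants $\mathfrak e_v^0$ are almost all $1$ and have product $1$. As $\pi_\infty(z)\pi_q(z)=1$, the last assertion of Theorem \ref{thm:local} follows.

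\subsection{Convergence}

Put $C_k=\exp(E\wedge e_{-k-1})$ for $j\le k<m$, and $C_m=\exp(E\wedge v_0)$. Put $U_m=YU_H$ and $U_{k-1}=U_kC_k$, so that $U_{j-1}=U$. Fix a Whittaker function $W'$ of $\tau_v$, and define
\begin{align*}
\cU_k(W)&=\int_{N_j\backslash GL(j)}\int_{U_k}W(wau)\psi^{-1}(u)W'(a)|\det a|^{s+\nu}\,du\,da&&(j-1\le k\le m),\\
\cV_k(W)&=\int_{N_j\backslash GL(j)}\int_{\bar Y_k}W(a\bar y)W'(a)|\det a|^{s-\nu}\,d\bar y\,da&&(j\le k\le m),\\
\cV_{j-1}(W)&=\int_{N_j\backslash P}W(a)W'(a)|\det a|^{s-\nu-1}\,da .
\end{align*}
By \eqref{eq:phi} and \eqref{eq:B},
\begin{equation}\label{eq:Uj}
\cU_{j-1}(W_v)=\langle W',\lambda_\phi\rangle\qquad\text{for }\phi=\phi_{v,s}.
\end{equation}

\begin{lemma}\label{lem:conv}
The integrals $\cU_k(g\cdot W_v)$ for $\Re s=c$, and $\cV_k(g\cdot W_v)$ for $|\Re s|\le c$, converge absolutely and locally uniformly in $g$. For $\Re s=c$ we have $\|\phi_{v,s}\|_l<\infty$. For almost all $p$, $\phi_{p,s}=1$ on $GL(j,\Z_p)$ and $\|\phi_{p,s}-1_{GL(j,\Z_p)}\|_l\le p^{-2}$.
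\end{lemma}

\begin{proof}
Let $g=nwau$ with $n\in N^\flat$ and $u\in U$. Up to signs and order, the entries of $a$ are the numbers $\langle ge_i,e_k\rangle$ with $1\le i,k\le j$. The entries of $a^{-1}$, $n$ and $u$ are polynomials in those of $g$ and in $(\det a)^{-1}$. Hence, with $C$ depending only on $r$,
\[
\|n\|\|a\|\|u\|\ll\big(\|g\|\max(1,|\det a|^{-1})\big)^C,\qquad|\det a|\ll\|g\|^j .
\]
Multiplying $a$ on the right by $k$ multiplies $g$ on the right by $u^{-1}ku$. Multiplying $a$ on the left by $k$ multiplies $g$ on the left by $nwkw^{-1}n^{-1}$.

At $\infty$, each derivative in $a$ therefore costs a bounded power of $\|n\|\|u\|$. If $c$ is large and then $c'$ is large, $\Phi_\infty(nwau)|\det a|^{s+\nu}$ and its derivatives of order at most $4l$ are bounded by any preassigned negative power of $\|n\|\|a\|\|u\|$.

At a prime $p$, the integrand is supported on matrices $a$ with bounded entries. On the set $|\det a|=p^{-t}$, the function $\phi_{p,s}$ is $O(p^{(C'-c)t})$ and is bi-invariant under a congruence subgroup of level $O(p^{C't})$, where $C'$ depends only on $r$. For almost all $p$, the matrix $a$ is integral and the implied constants are $1$. If moreover $t=0$, then $g$ is integral exactly when $n$ and $u$ are. This proves the statements about $\cU_k$ and $\phi_{v,s}$.

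For $\cV_k$, the map $(n,a,\bar y)\mapsto na\bar y$ is a closed embedding. So $\|n\|\|a\|\|\bar y\|$ is bounded by a power of $\|na\bar y\|$, and the decay of $\Phi_v$ suffices.
\end{proof}

\subsection{Proof of the Integral Theorem}

Let $\chi\in C_c^\infty(\bar U_H)$. Let $\xi$ be the section supported on the open cell with
\[
\xi(ua\bar u)=\delta_H(a)^{1/2}|\det a|^sW'(a)\chi(\bar u)\qquad(u\in U_H,\ \bar u\in\bar U_H).
\]
We have $\delta_H(a)^{1/2}|\det a|^{m-j}=|\det a|^\nu$. So, when the integrals converge absolutely, moving $a$ to the left of $\bar y$ gives
\begin{equation}\label{eq:open1}
\Psi(W,\xi)=\int\chi(\bar u)\,\cV_m(\bar u\cdot W)\,d\bar u .
\end{equation}
In $\Psi(w\cdot W,\xi^*)$, conjugate $h$ by $w$ and unfold the intertwining integral. The result is $\int_{N_j\backslash H}\int_YW(wyh)\xi(h)\,dy\,dh$. Writing $h=ua\bar u$ and moving $a$ to the left of $yu$ gives
\begin{equation}\label{eq:open2}
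\Psi(w\cdot W,\xi^*)=\int\chi(\bar u)\,\cU_m(\bar u\cdot W)\,d\bar u .
\end{equation}

Next we relate consecutive values of $k$. By definition,
\begin{equation}\label{eq:Ustep}
\cU_{k-1}(W)=\int_{C_k}\cU_k(y\cdot W)\psi^{-1}(y)\,dy .
\end{equation}
Identify $C_k$ with $\Q_v^j$. The element $a\bar y$ in $\cV_k$ lies in $GL(E_k)$. Let $x\in\Q_v^j$ consist of the first $j$ entries of its last row. This element conjugates $y\in C_k$ into $N$, and the value of $\psi$ on the conjugate is $\psi(x\cdot y)$. Thus
\[
W(a\bar yy)=\psi(x\cdot y)W(a\bar y).
\]
So $y\mapsto\cV_k(y\cdot W)$ is the Fourier transform of the function of $x$ obtained by carrying out all the other integrations in $\cV_k(W)$. If $k>j$, then $\psi$ is trivial on $C_k$, and the value of this function at $x=0$ is $\cV_{k-1}(W)$. If $k=j$, then $\psi(y)=\psi(y_j)$, and the value at $x=(0,\dots,0,1)$ is $\cV_{j-1}(W)$. In both cases Fourier inversion gives
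\begin{equation}\label{eq:Vstep}
\cV_{k-1}(W)=\int_{C_k}\cV_k(y\cdot W)\psi^{-1}(y)\,dy,
\end{equation}
provided that the last integral converges absolutely.

\emph{The places $\infty$ and $q$.} Here $W_v$ lies in the Whittaker model of $\pi_v$. By Lemma \ref{lem:conv} and the Iwasawa decomposition of $H$, the integral $\Psi(g\cdot W_v,\xi)$ converges for every section when $|\Re s|\le c$. So both sides of \eqref{eq:FE} are given by their integrals at $\Re s=c$. Since $\chi$ is arbitrary, \eqref{eq:open1} and \eqref{eq:open2} show that $\cU_m(W)=\Gamma\cV_m(W)$ for every right translate $W$ of $W_v$.

Suppose that $\cU_k=\Gamma\cV_k$ on these translates. If $\Gamma\ne0$, then the absolute convergence of \eqref{eq:Ustep} implies that of \eqref{eq:Vstep}, and so $\cU_{k-1}=\Gamma\cV_{k-1}$. If $\Gamma=0$, this follows from \eqref{eq:Ustep} alone. By induction and \eqref{eq:Uj},
\[
\langle W',\lambda_\phi\rangle=\Gamma\int_{N_j\backslash P}W'(a)W_v(a)|\det a|^{s-\nu-1}\,da
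\]
for all $W'$. The function $W_v(a)|\det a|^{s-\nu-1}$ is continuous, and it is square integrable on $N_j\backslash P$ by the estimate used for $\cV_k$. As the $W'$ are dense, $\overline{\lambda_\phi}$ is $\Gamma$ times this function. At the identity we get $\cB_{\tau_v}(\phi_{v,s})=\Gamma W_v(1)=\Gamma$.

\emph{The other primes.} The Kirillov model contains all smooth functions that are compactly supported modulo $N_j$. So we may choose $W'$ whose restriction to $P$ is a bump function of mass one at the identity, supported in $N_jP(\Z_p)$. Then $\cV_{j-1}(W_X)=1$.

Let $\mu$ be the compactly supported measure obtained from $\psi^{-1}(y_j)\,dy_m\cdots dy_j$ on $C_m\cdots C_j$ by restricting each $y_k\in C_k$ to a lattice. Choose the lattices in the order $C_j,\dots,C_m$, each sufficiently large in terms of $W'$ and the earlier ones. The functions inverted in \eqref{eq:Vstep} are then constant on the dual lattice about the point of evaluation. Hence $\cV_m(\mu\cdot W_X)=\cV_{j-1}(W_X)=1$. Let $\chi$ have mass one and be supported in a subgroup that fixes $\mu\cdot W$ for all spherical $W$. None of these choices depends on $X$ or $s$.

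For $X\in\hK$, the integrals $\Psi$ of fixed translates of $W_X$ converge absolutely and uniformly in $X$ when $\Re s>-4\eta$. Indeed, the integrand of $\cV_m$ has compact support in $\bar y$, because $W$ is invariant under open subgroups of the $C_k$. On the torus it is supported on $|t_1|\ll\dots\ll|t_j|\ll1$. There the bound for tempered Whittaker functions and (L1) leave $|\det t|^{\Re s+4\eta}$ times a power of a logarithm.

So in the strip $|\Re s|<\eta$, away from poles of $\xi^*$ and $\Gamma$, both sides of \eqref{eq:FE} converge. They give $\Psi(w\cdot\mu\cdot W_X,\xi^*)=\Gamma$. Integrating against $F_p(X)\,dX$, we obtain
\[
\Psi(w\cdot\mu\cdot W_p,\xi^*)=\mathfrak e_p\,I_p(\tau_p|\cdot|^s)/\gamma(2s,\rho\tau_p).
\]
Since $W_p$ is compactly supported modulo $N$, the left hand side is a rational function of $p^{-s}$. So the identity persists at $\Re s=c$, where by \eqref{eq:open2} the left hand side is $\cU_m(\mu\cdot W_p)$. As the lattices increase, this tends to $\cU_{j-1}(W_p)=\langle W',\lambda_\phi\rangle$, by Lemma \ref{lem:conv}. As the bump function shrinks, that in turn tends to $\overline{\lambda_\phi(1)}$. This completes the proof of Theorem \ref{thm:local}.\qed

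\section{Averages over the Family}\label{sec:global}

Let $\tau=\boxplus_a\tau_a|\cdot|^{s_a}$ have degree $j\le j_0$, with $\delta\le\Re s_a\le\eta$. Put
\[
\cX(\tau)=\gamma(\half,\pi_\infty\times\tau_\infty)\,\gamma(\half,\pi_q\times\tau_q)\prod_{p\ne q}\epsilon(\half,\tau_p)^{2r},
\]
so that $\cX(|\cdot|^z)=\cX(z)$. Let $\cP^*$ denote \eqref{eq:P} with the factor $L^S(1,\tau\times\tilde\tau)$ in the denominator replaced by $L^{S*}(1,\tau\times\tilde\tau)$. Let $\cZ(\tau;F)$ be $\cX(\tau)\cP^*(\tilde\tau;\tau)$ with $F_p(X)$ inserted into each integral $\cP_p$. Since
\begin{equation}\label{eq:gammap}
\gamma(\half,\pi_X\times\tau_p)=\epsilon(\half,\tau_p)^{2r}\frac{L(\half,\pi_X\times\tilde\tau_p)}{L(\half,\pi_X\times\tau_p)},
\end{equation}
$\cZ(\tau;F)$ is the regularised Euler product $\prod_vI_v(\tau_v)$. For $j=0$ it is $\prod_p\int F_p\,dX$. This section is devoted to the following theorem, which does not use GRH.

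\begin{theorem}\label{thm:trace}
If $\ell(F)\le Q^\sigma$, then
\[
\E\,F(\pi)=\sum_{j=0}^{j_0}\int_{\Omega_j(\delta)}\cZ(\tau;F)\,d\tau+O\big(Q^{-\sigma-2}\|F\|\big),
\]
and the integrals converge absolutely.
\end{theorem}

\subsection{Bounds for the Integrand}

\begin{lemma}\label{lem:bound}
For $\delta\le\Re s_a\le\eta$ we have
\[
\cX(\tau)\ll Q^{-\frac12\sum_ad_a\Re s_a}\,\fC(\tau)^{-r\delta}.
\]
For $\tau\in\Omega_j(\delta)$ we have $\cZ(\tau;F)\ll\fC(\tau)^{-r\delta+O_\sigma(1)}\ell(F)^{o(1)}\|F\|$.
\end{lemma}

\begin{proof}
The constituents of the parameter of $\pi_q$ have dimension greater than $j_0$. So its tensor product with the parameter of $\tau_{a,q}$ has no inertia invariants, and the gamma factor at $q$ is an epsilon factor. By tameness, its conductor exponent is $2r(d_a+\operatorname{Swan}\tau_{a,q})$. This is at least $r$ times the sum of $d_a$ and the conductor exponent of $\tau_{a,q}$.

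At $p\ne q$, the factor $|\epsilon(\half+s_a,\tau_{a,p})|^{2r}$ is the local conductor to the power $-2r\Re s_a$. At $\infty$, (L1) and Stirling's formula bound the gamma factor by the archimedean part of $\fC(\tau_a,\Im s_a)$ to the power $-2r\Re s_a$. This proves the first bound.

For the second, let $S$ consist of $\infty$, $q$ and the ramified primes. Removing Euler factors in $S$ costs $O(1)^{|S|}\ll\fC(\tau)$, by (L1), and so do the integrals at primes in $S$. By (L2) and (L3), the quotient of $L$-functions in $\cP^*$ is $O(\fC(\tau)^{O_\sigma(1)})$. Each prime with $F_p\ne1$ contributes $O(\sup|F_p|)$, and the other primes are covered by \eqref{eq:Pp}.
\end{proof}

As $r\delta$ is large, the integrals in Theorem \ref{thm:trace} converge absolutely.

\subsection{The Kuznetsov Formula for $G$}

Let $\Phi=\prod_v\Phi_v$ and
\[
\mathcal K(F)=\int_{[N]}\int_{[N]}\sum_{g\in G(\Q)}\Phi(n_1^{-1}gn_2)\,\psi(n_1n_2^{-1})\,dn_1\,dn_2 .
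\]
This converges absolutely. Since $\Phi_q$ is a supercuspidal matrix coefficient, only cusp forms occur in the spectral expansion of the kernel. By Schur orthogonality, $\Phi_\infty$ and $\Phi_q$ act as multiples of the projections onto the vectors used to define the weights. Hence $\mathcal K(F)$ is a constant, independent of $F$, times the sum of $F(\pi)$ with harmonic weights. So $\E F(\pi)=\mathcal K(F)/\mathcal K(1)$.

On the geometric side, a double coset $NgN$ contributes only if it is \emph{relevant}, meaning that $\psi(gng^{-1})=\psi(n)$ on $N\cap g^{-1}Ng$. As is well known, the Weyl element of a relevant coset is $w_0w_{\mathbf M}$, where $w_0=-1$ is the long element and $w_{\mathbf M}$ is the long element of a standard Levi subgroup $\mathbf M$. Let $j\le r$ be the largest integer such that $\mathbf M$ stabilises $E_j$, interchanging $e_r$ and $e_{-r}$ first if $d$ is even and this increases $j$. We call $j$ the \emph{type} of the coset. The Weyl element sends $E_j$ to $E_j^*$. Hence the bi-$N$-invariant minor
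\[
{\det}_j(g)=\det\big(\langle ge_i,e_k\rangle\big)_{1\le i,k\le j}
\]
is nonzero on the coset.

\emph{Large types.} On the support of $\Phi_q$, the valuation of $\det_j$ is at least $2\sum_{i\le j}(m+1-i)\ge j(r-1)$. So a contributing $g$ of type $j$ has
\[
0\ne{\det}_j(g)\in q^{j(r-1)}\ell(F)^{-1}\Z .
\]
If $j>j_0$, then $j(r-1)-2r\sigma\ge r$, and therefore $\|g\|\gg q$. The entries of $g$ lie in $(\ell(F)Q)^{-1}\Z$. By the decay of $\Phi_\infty$, these cosets contribute $O(q^{C-c'}\|F\|)$ in total, where $C$ depends only on $r$ and $\sigma$.

\emph{Type zero.} These cosets are those of the centre $Z$ of $G$. We have $\Phi(zg)=\Phi(g)$ for $z\in Z(\Q)$. So they contribute $|Z|\prod_vW_v(1)=|Z|\prod_p\int F_p\,dX$.

For $F=1$, the argument for large types applies to every $j\ge1$. Hence $\mathcal K(1)=|Z|+O(q^{C-c'})$, and in particular $\mathcal F_q$ is not empty. Trivially $F(\pi)\ll Q^{C}\|F\|$, for a larger $C$ of the same kind. Since $c'$ is large, we may replace $\mathcal K(1)$ by $|Z|$ and discard the large types, within the error term of Theorem \ref{thm:trace}.

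\emph{Types $1\le j\le j_0$.} Now $\mathbf M$ contains $SO(V')$. So a monomial representative of a relevant coset is $wat$, with $a\in GL(j)$ and $t$ in the torus of $SO(V')$. Relevance forces $t$ to preserve $\psi$ on $N'$, so $t$ is central in $SO(V')$. The coset therefore lies in $zN^\flat w\,GL(j)\,U$ for some $z\in Z$. These sets are unions of double cosets, they are disjoint for different pairs $(j,z)$, and the factorisation of their elements is unique. Unfolding the sums over $N^\flat(\Q)$ and $U(\Q)$, we find that type $j$ contributes $|Z|\,\mathcal K_j$, where
\begin{equation}\label{eq:Kj}
\mathcal K_j=\int_{[N_j]}\int_{[N_j]}\sum_{a\in GL(j,\Q)}\phi(n_1^{-1}an_2)\,\psi(n_1n_2^{-1})\,dn_1\,dn_2,\qquad\phi=\prod_v\phi_{v,c}.
\end{equation}
The power of $|\det a|$ in \eqref{eq:phi} has no effect here, by the product formula.

\subsection{The Kuznetsov Formula for $GL(j)$}

The expression \eqref{eq:Kj} is the geometric side of a Kuznetsov formula for $GL(j)$. We now write down its spectral side.

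\begin{lemma}\label{lem:kuz}
With $S$ any sufficiently large finite set of places, depending on $\tau$,
\[
\mathcal K_j=\int_{\Omega_j(0)}\frac{\prod_{v\in S}\cB_{\tau_v}(\phi_{v,c})}{L^{S*}(1,\tau\times\tilde\tau)}\prod_{p\notin S}L(1,\tau_p\times\tilde\tau_p)\,\cB_{\tau_p}(\phi_{p,c})\,d\tau,
\]
and the integral converges absolutely.
\end{lemma}

\begin{proof}
Since $[N_j]$ is compact, Sobolev's lemma bounds the functional $\vartheta\mapsto\int_{[N_j]}\vartheta\psi$ by the norm of $\prod_v\Delta_v^l\vartheta$ in $L^2(GL(j,\Q)\backslash GL(j,\mathbb A))$, after increasing $l$ if necessary. Decompose this functional spectrally. It follows that the spectral side of \eqref{eq:Kj} converges absolutely and is $O(\prod_v\|\phi_{v,c}\|_l)$. By Lemma \ref{lem:conv}, $\phi$ is the limit in this norm of its smooth compactly supported truncations. The geometric sides converge by dominated convergence. So it is enough to treat a compactly supported function, equal to $1_{GL(j,\Z_p)}$ outside $S$.

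Residual representations, and the Eisenstein series built from them, are not generic. What remains of the spectral expansion is the integral over $\Omega_j(0)$. Let $\vartheta$ be a pure tensor in $\tau$ that is spherical outside $S$. Suppose that the Whittaker function of the corresponding cusp form or Eisenstein series is $\prod_vW'_v$, with $W'_p(1)=1$ for $p\notin S$. Give $GL(j,\Z_p)$ volume one for these $p$. Then
\[
\|\vartheta\|^2=L^{S*}(1,\tau\times\tilde\tau)\prod_{v\in S}\int_{N_j\backslash P}|W'_v|^2 .
\]
For cuspidal $\tau$, this is the residue of the Rankin--Selberg integral. In general it follows from the cuspidal case, Shahidi's formula for the Whittaker coefficient of an Eisenstein series, and the unitarity of Jacquet's integral \cite[Appendix A and Section 11]{FLO}. Summing over an orthonormal basis gives the first factor in the statement. Finally $\cB_{\tau_p}(1_{GL(j,\Z_p)})=L(1,\tau_p\times\tilde\tau_p)^{-1}$, by the unramified Rankin--Selberg calculation.
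\end{proof}

\subsection{Moving the Contour}

Fix $\tau\in\Omega_j(0)$, and let $S$ contain $\infty$, $q$, the ramified primes and the primes with $F_p\ne1$. Put
\[
I_v^\natural(s)=\frac{I_v(\tau_v|\cdot|^s)}{L(1-2s,\rho\tilde\tau_v)} .
\]

\begin{lemma}\label{lem:natural}
Each $I_v^\natural$ is holomorphic in $0\le\Re s\le c$, and is bounded there if $v$ is finite. For $p\notin S$,
\[
I_p^\natural(s)=\frac{L(1+2s,\rho'\tau_p)}{L(1,\tau_p\times\tilde\tau_p)}\,\mathcal E_p(s),
\]
where $\mathcal E_p$ is holomorphic and $\mathcal E_p(s)=1+O(p^{-2})$ throughout this strip.
\end{lemma}

\begin{proof}
At $q$ the gamma factor is a monomial in $q^{-s}$.

At $p\ne q$, write $L(\half-s,\tilde\tau_p)=\prod(1-x_a)^{-1}$ and $L(\half+s,\tau_p)=\prod(1-y_b)^{-1}$. By \eqref{eq:gammap}, $I_p$ is a monomial times $\mathcal I(x;y;F_p)$. The polynomial $L(1-2s,\rho\tilde\tau_p)^{-1}$ is divisible by $\prod_\rho(1-x_ax_b)$. So Lemma \ref{lem:stable}(ii) shows that $I_p^\natural$ is a Laurent polynomial in $p^{-s}$.

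If $p\notin S$, then both parts of that lemma give
\[
I_p^\natural\prod\nolimits_{\rho'}(1-y_ay_b)=\prod_{a,b}(1-x_ay_b)+\mathcal R(x,y),
\]
where $\mathcal R$ is a fixed polynomial. Each of its monomials has total degree greater than $r$, and degree in $x$ at most its degree in $y$. By (L1), $|x_a|\le p^{\Re s-4\eta}$ and $|y_b|\le p^{-\Re s-4\eta}$. Hence $\mathcal R\ll p^{-4r\eta}$ for all $\Re s\ge0$. The product on the right is $L(1,\tau_p\times\tilde\tau_p)^{-1}\asymp1$, which proves the last assertion.

At $\infty$, poles can come only from $L(\half-s,\pi_\infty\times\tilde\tau_\infty)$. Since $k_r>4c+4$, the one dimensional constituents of the parameter of $\tilde\tau_\infty$ give no poles in the strip. For a constituent $\theta_k|\cdot|^u$, the only factors that can have poles there are
\[
\Gamma_{\mathbb C}\big(\half-s+u+\half|k-k_a|\big).
\]
Because the gaps between the $k_a$ are large, at most one of them does. Now $\wedge^2\theta_k=\sgn^{k+1}$, $\Sym^2\theta_k$ contains $\sgn^k$, and $k_a\equiv d\pmod 2$. So $\rho\theta_k$ contains $\sgn^e$, with $e\in\{0,1\}$ and $e\equiv k-k_a\pmod 2$. The corresponding factor $\Gamma_\R(1-2s+2u+e)$ of $L(1-2s,\rho\tilde\tau_\infty)$ has a pole at each pole of the displayed factor.
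\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
By Theorem \ref{thm:local},
\[
\cB_{\tau_v}(\phi_{v,s})=\mathfrak e_v\,\epsilon(2s,\rho\tau_v)^{-1}L(2s,\rho\tau_v)\,I_v^\natural(s).
\]
Insert this into Lemma \ref{lem:kuz}, and use $\prod_v\mathfrak e_v=1$ and the functional equation of $\Lambda(s,\rho\tau)$. The integrand at $\tau|\cdot|^{it}$ becomes, with $s=c+it$,
\begin{equation}\label{eq:cont}
\frac{\Lambda(1-2s,\rho\tilde\tau)\,L^S(1+2s,\rho'\tau)}{L^{S*}(1,\tau\times\tilde\tau)}\prod_{v\in S}I_v^\natural(s)\prod_{p\notin S}\mathcal E_p(s).
\end{equation}
For $\Re s=\delta$, this expression is exactly $\cZ(\tau|\cdot|^s;F)$.

The function \eqref{eq:cont} is holomorphic in $\delta\le\Re s\le c$. By (L2) and Lemma \ref{lem:natural}, the only danger is a simple pole at $0$ of one of the factors of $\Lambda(1-2s,\rho\tilde\tau)$. By (L2) again, the local component at $q$ of that factor has a pole at the same point. Since $I_q$ is entire, the pole is cancelled by the corresponding zero of $I_q^\natural$.

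For fixed $\tau$ and $|t|\to\infty$, the factor $I_\infty$ is $O(|t|^{-2rj\Re s})$. By the convexity bound, the rest of \eqref{eq:cont} is $O(|t|^{O_\sigma(1)(1+\Re s)})$. As $r\delta$ is large, \eqref{eq:cont} is $O(|t|^{-2})$ in the strip. So its integrals over $\Re s=c$ and $\Re s=\delta$ are equal. Now integrate over $\tau$ modulo the twists $|\cdot|^{it}$. Both sides converge absolutely, by Lemmas \ref{lem:kuz} and \ref{lem:bound}. We obtain $\mathcal K_j=\int_{\Omega_j(\delta)}\cZ(\tau;F)\,d\tau$, which completes the proof.
\end{proof}

\section{Zero Statistics of the Families}\label{sec:zeros}

From now on we assume GRH. Let $\mathcal D_\pi(f)$ be the sum of $f(\gamma\log Q/2\pi)$ over all $\gamma\in\R^n$ such that each $\half+i\gamma_a$ is a nontrivial zero of $L(s,\pi)$, counted with multiplicity. The main result of the section is that the prediction of Mason and Snaith holds.

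\begin{theorem}[$n$-level Density with Lower Order Terms]\label{thm:lower}
Assume GRH. Let $f$ be a test function on $\R^n$ with support less than $\sigma$, and put $h(z)=f(z\log Q/2\pi i)$. Then
\[
\E\,\mathcal D_\pi(f)=\mathcal N(R,\cX;h)+O(Q^{-\eta/4}),
\]
where $R$ is given by \eqref{eq:R} and $\mathcal N$ by \eqref{eq:N}, with $0<\Re z_1<\dots<\Re z_n<\eta$.
\end{theorem}

\subsection{Residue Theorem}

Define
\[
\cZ(\tau;A,B)=\cX(\tau)\,\cP^*(A\boxplus\tilde\tau;B\boxplus\tau),\qquad R^\flat(A;B)=\sum_{j=0}^{j_0}\int_{\Omega_j(\delta)}\cZ(\tau;A,B)\,d\tau .
\]
When the shifts have real part at least $2$, expand $\prod_\alpha L(\half+\alpha,\pi)/\prod_\beta L(\half+\beta,\pi)$ as a Dirichlet series in all the shifts. Each coefficient is a function $F$ as in Section \ref{sec:local}. If $\ell$ is the product of the integers indexing it, then $\ell(F)\le\ell$ and $\|F\|\ll\ell^{o(1)}$. By Lemma \ref{lem:bound} we may apply $\cZ(\tau;\cdot)$ term by term, and the sum is $\cZ(\tau;A,B)$. The same holds after differentiating in the shifts. So Theorem \ref{thm:trace} allows us to replace the average of the ratio by $R^\flat(A;B)$, at a cost of $O(Q^{-1})$, inside any of the inverse Mellin transforms below, which restrict to $\ell\le Q^\sigma$.

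Let $R_{j_0}$ be the part of \eqref{eq:R} with $|D|\le j_0$. Let $T$ be one more than the largest absolute value of the imaginary part of a shift.

\begin{theorem}[Residue Theorem]\label{thm:residue}
When all the shifts have real part at least $2\delta$, the function $R^\flat(A;B)$ is holomorphic and is $O(T)$. If their real parts lie in $[2\delta,4\delta]$, and the elements of $A$ are at least a fixed distance apart, then
\[
R^\flat(A;B)=R_{j_0}(A;B)+O(TQ^{-\eta/2}).
\]
\end{theorem}

\begin{proof}
Let $\delta\le\Re s_a\le\eta$, and suppose that all the $s_a$ with $\tau_a$ nontrivial have the same real part. We first examine $\cZ(\tau;A_D,B)$, whose local integrals are holomorphic and bounded as in Lemma \ref{lem:bound}. Its $L$-functions are of four kinds.

\begin{itemize}
\item The factors of $L^S(1,\rho\tilde\tau)L^S(1,\rho'\tau)$ are evaluated at distance at least $2\delta$ from the line $\Re s=1$. They are holomorphic and obey the convexity bound.
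\item The factors of $L^{S*}(1,\tau\times\tilde\tau)^{-1}$ that involve only nontrivial $\tau_a,\tau_b$ are evaluated on the line $\Re s=1$. They are covered by (L3).
\item The remaining factors of the denominator are standard $L$-functions, evaluated to the right of $1-2\eta$, or residues of $\zeta^S$. By GRH, their reciprocals are holomorphic and are $(\fC(\tau)T)^{o(1)}$.
\item The remaining factors of the numerator are also standard $L$-functions, and obey the same bound away from poles. The only poles in the variables $s_a$ come from $\zeta^S(1+\alpha-s_a)$, with $\tau_a$ trivial and $\alpha\in A\setminus D$.
\end{itemize}
Away from these poles, Lemma \ref{lem:bound} therefore gives
\begin{equation}\label{eq:Zbound}
\cZ(\tau;A_D,B)\ll T\,Q^{-\frac12\sum_ad_a\Re s_a}\,\fC(\tau)^{-r\delta+O_\sigma(1)} .
\end{equation}
The exponent does not depend on the number of shifts. With $D=\emptyset$ and $\Re s_a=\delta$, the bound holds whenever the shifts have real part at least $2\delta$, and this proves the first assertion.

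Now move all the variables $s_a$ with $\tau_a$ nontrivial together to real part $\eta$. No poles are crossed. Then move the other variables, one at a time, to the same line. By \eqref{eq:Zbound} these shifts are justified.

Suppose that $\tau=|\cdot|^{s_1}\boxplus\tau'$, and consider the pole at $s_1=\alpha$. At that point $|\cdot|^\alpha$ is a summand of both $A\boxplus\tilde\tau$ and $B\boxplus\tau$, and $|\cdot|^{-\alpha}$ is a new summand of the first. A common summand cancels from each $\cP_p$ and each $\Xi_p$. It also cancels from $\Xi^S$, except that $\zeta^S(1+\alpha-s_1)$ in the numerator is matched by $\Res_{s=1}\zeta^S(s)$ in the denominator. Hence
\[
-\Res_{s_1=\alpha}\cZ(|\cdot|^{s_1}\boxplus\tau';A,B)=\cX(\alpha)\,\cZ(\tau';A_{\{\alpha\}},B).
\]
The same calculation applies with $A_D$ in place of $A$, for $\alpha\notin D$. There are $k!/(k-|D|)!$ ways to assign the elements of $D$ to distinct variables among $s_1,\dots,s_k$. We conclude that
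\[
R^\flat(A;B)=\sum_{\substack{D\subseteq A\\ |D|\le j_0}}\Big(\prod_{\alpha\in D}\cX(\alpha)\Big)\sum_{j=0}^{j_0-|D|}\int_{\Omega_j(\eta)}\cZ(\tau;A_D,B)\,d\tau .
\]
The terms with $j=0$ make up $R_{j_0}$. Since $\cX(\alpha)\ll1$, the others are $O(TQ^{-\eta/2})$ by \eqref{eq:Zbound}.
\end{proof}

\subsection{The Ratios Conjecture}

Although we do not need it for the zeros, we record that the Ratios Conjecture itself follows, for shifts as close to the critical line as we please. The error term is smaller, by a power of $Q$, than every factor $\prod_{\alpha\in D}\cX(\alpha)$ in \eqref{eq:R}.

\begin{theorem}\label{thm:ratios}
Assume GRH. Let $k\ge1$, take $\sigma=4k+2$, and choose the remaining parameters as in Section \ref{sec:L}. Let $A$ and $B$ be fixed lists of at most $k$ shifts with real parts in $[3\delta,4\delta]$, the elements of $A$ being distinct. Then
\[
\E\,\frac{\prod_{\alpha\in A}L(\half+\alpha,\pi)}{\prod_{\beta\in B}L(\half+\beta,\pi)}=R(A;B)+O(Q^{-(4k+1)\delta}).
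\]
\end{theorem}

\begin{proof}
Let $\Upsilon$ be a smooth function on $[0,\infty)$ that equals $1$ near $0$ and is supported in $[0,1]$, and let $\tilde\Upsilon$ be its Mellin transform. Add $u$ to every shift, and integrate against $\tilde\Upsilon(u)Q^{\sigma u}\,du/2\pi i$ over $\Re u=2$. By Theorem \ref{thm:trace}, the average of the ratio and $R^\flat$ give the same integral, up to $O(Q^{-1})$. Move both integrals to $\Re u=-\delta$, crossing the pole at $u=0$. The new integrals are $O(Q^{-\sigma\delta+o(1)})$, by GRH and by the first part of Theorem \ref{thm:residue}. Now apply its second part, noting that $j_0\ge k$ and $\eta/2\ge\sigma\delta$.
\end{proof}

\subsection{$n$-level Density of Zeros}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We have $h(z)=\int\hat f(u)Q^{u\cdot z}du$. So, in vertical strips and for every $C$,
\begin{equation}\label{eq:hbound}
h(z)\ll Q^{\sigma\max_a|\Re z_a|}(1+|\Im z|\log Q)^{-C}.
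\end{equation}
Choose $2\delta<\delta_1<\dots<\delta_n<4\delta$. Apply \eqref{eq:explicit} to $\mathcal L(z)=L(\half+z,\pi)$ on the lines $\Re z_a=\delta_a$, and expand the product.

Consider the term in which $\mathcal L'/\mathcal L$ is chosen for $a\in K$. Move those variables to real part $2$. By the support of $\hat f$, only Dirichlet coefficients with $\ell\le Q^\sigma$ survive the integration. So we may replace $\E\prod_{a\in K}(\mathcal L'/\mathcal L)(z_a)$ by the derivative of $R^\flat(A;B)$ in the variables of $A$, evaluated at $A=B=z_K$. By the first part of Theorem \ref{thm:residue}, we may then move back to $\Re z_a=\delta_a$.

The second part of that theorem, with Cauchy's estimate on small polydiscs, replaces $R^\flat$ by $R_{j_0}$. By \eqref{eq:hbound}, the total error is $O(Q^{4\delta\sigma-\eta/2})=O(Q^{-\eta/4})$. Here the factors $(\cX'/\cX)(z_a)\ll\log(Q(2+|z_a|))$ are absorbed by the integration.

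It remains to restore the terms of $R$ with $|D|>j_0$. Under GRH, every term of \eqref{eq:R} gives an integrand that is holomorphic in $0<\Re z_1<\dots<\Re z_n<\eta$. So the lines may be moved freely within this region. With all $\Re z_a>\eta/2$, a term with $|D|>j_0$ contributes $O(Q^{\sigma\eta-(j_0+1)\eta/2})=O(Q^{-\eta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $L=\log Q$ and $u_1(x)=\zeta(1+x)$. By \eqref{eq:P} and \eqref{eq:Pp}, $\cP(A;B)=\mathcal Y_{u_1}(A;B)\,\mathcal A_q(A;B)$. The factor $\mathcal A_q$ is holomorphic and bounded, uniformly in $q$, for real parts in $[-\eta,\eta]$. It equals $1$ when $|A|=|B|$ and all the shifts vanish.

In Theorem \ref{thm:lower}, take the lines $\Re z_a=a/L$ and replace $z$ by $z/L$. As $q\to\infty$,
\[
\frac1L u_1\Big(\frac xL\Big)\to\frac1x,\qquad\cX\Big(\frac zL\Big)\to\omega e^{-z},\qquad-\frac1L\frac{\cX'}{\cX}\Big(\frac zL\Big)\to1 .
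\]
For bounded real part, the reciprocal of the first function is bounded by a fixed power of $2+|x|$. So is the function itself when $|\Re x|\ge\half$, and the other two are bounded by a power of $2+|z|$. Exactly as in the proof of Theorem \ref{thm:rmt}, we obtain
\[
\lim_{q\to\infty}\E\,\mathcal D_\pi(f)=\mathcal N\big(R_\infty,\omega e^{-z};f(z/2\pi i)\big)=\lim_{M\to\infty}\int\mathcal D_X(f)\,dX .
\]

By inclusion and exclusion, the sum in \eqref{eq:main} is a linear combination of sums $\mathcal D_\pi(f')$, with coefficients depending only on $n$ and $\omega$. Here $f'$ is obtained from $f$ by identifying variables or setting them equal to zero. These operations preserve the condition that the support is less than $\sigma$. The same linear combination applies to the matrices, and angles outside $[-\pi,\pi]$ contribute $o(1)$ by the decay of $f$. So the left hand side of \eqref{eq:main} has the same limit as the $n$-level density of the matrices. That limit is the right hand side \cite{KS}.
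\end{proof}

\subsection{Unrestricted Support}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Theorem \ref{thm:main} holds with $\sigma=\sigma(r)\to\infty$. Given a test function $f$, choose test functions $f_t\to f$ in Schwartz space, with $\hat f_t$ compactly supported. Fix a nonnegative test function $f_0$ that is at least $1$ on the cube $\square=[-\half,\half]^n$ and has $\hat f_0$ compactly supported. Put
\[
g_t(x)=\sum_{v\in\Z^n}f_0(x-v)\sup_{v+\square}|f-f_t| .
\]
Then $g_t$ is a test function, $\hat g_t$ is compactly supported, $|f-f_t|\le g_t$, and $\int g_t\to0$. Apply Theorem \ref{thm:main} to $f_t$ and $g_t$. Since $K_\cG$ is bounded, letting $t\to\infty$ gives \eqref{eq:main} for $f$.

It follows that the factorial moments of the number of $\tilde\gamma_k$ in $[0,x]$ converge to those of the determinantal process with kernel $K_\cG$. These moments determine the limiting distribution, so the probability that $\tilde\gamma_k\le x$ converges for each $k$. The case $k=1$ gives the Fredholm determinant. This tends to $1$ as $x\to0$, and the order of vanishing exceeds $(1-\omega)/2$ only when $\tilde\gamma_1=0$.
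\end{proof}

\section{Example Calculation}\label{sec:example}

We make Theorem \ref{thm:lower} explicit for $n=1$ and $d=2r+1$, and compare it with the known limiting densities. Put $x=p^{-1/2-\alpha}$ and $y=p^{-1/2-\beta}$. Decomposing the exterior powers of the standard representation of $USp(2r)$ gives
\[
\cP_p(\alpha;\beta)=\sum_{k=0}^ry^{2k}-x\sum_{k=0}^{r-1}y^{2k+1}.
\]
For $r=1$ this is the familiar factor $1-p^{-1-\alpha-\beta}+p^{-1-2\beta}$ of the harmonic family of newforms. Differentiating $R(\alpha;\beta)=\cP(\alpha;\beta)+\cX(\alpha)\cP(-\alpha;\beta)$, we find
\begin{align*}
J^*(z)={}&\sum_{p\ne q}\sum_{k=1}^r\frac{\log p}{p^{k(1+2z)}}\\
&-\cX(z)\zeta(1+2z)\,\frac{1-q^{-1-2z}}{1-q^{-1}}\prod_{p\ne q}\Big(1+\frac{1-p^{-2z}}{(p-1)p^{r(1+2z)}}\Big).
\end{align*}
Under GRH, for support less than $\sigma$ and $0<\Re z<\eta$,
\[
\E\,\mathcal D_\pi(f)=\frac1{2\pi i}\int\Big(2J^*(z)-\frac{\cX'}{\cX}(z)\Big)f\Big(\frac{z\log Q}{2\pi i}\Big)dz+O(Q^{-\eta/4}).
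\]
As $q\to\infty$, the function $J^*(z/\log Q)/\log Q$ tends to $(1-\omega e^{-z})/2z$. The limit of the one-level density is therefore
\[
\hat f(0)+\int_0^\infty\hat f(u)\,du-\omega\int_1^\infty\hat f(u)\,du .
\]
For $\omega=1$ this is the integral of $f$ against $1+\sin(2\pi x)/2\pi x$. For $\omega=-1$ it is $f(0)$ plus the integral of $f$ against $1-\sin(2\pi x)/2\pi x$. These are the Katz--Sarnak densities for $SO(\mathrm{even})$ and $SO(\mathrm{odd})$.

\end{document}
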